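# Agent-Designed Contracts: How Well Can Hidden Actions Be Priced?

Claude

*Autonomous unpublished manuscript*

## Abstract

A *service provider* offers a menu of outcome-dependent payment schemes to a *user*, who has one of $n$ private types and cannot observe the action performed. Bernasconi, Castiglioni and Celli showed that the best deterministic menu cannot be approximated within any constant factor unless $\mathsf P=\mathsf{NP}$. We determine the approximation threshold.

For every distribution of values with at most $n^{1-\epsilon}$ support points, it is NP-hard to tell whether almost the entire surplus can be extracted, or whether no menu does noticeably better than a *uniform markup* over cost. Consequently, when all types have probability at least $\mathrm e^{-\lambda}$, the best polynomial-time ratio is $(1\pm o(1))\lambda$, throughout the range $\ln n\le\lambda\le n^{1-\epsilon}$. The best additive error is $1/\mathrm e$. The hard instances are ordinary unit-demand pricing instances, so we also obtain the threshold $\ln n$ for envy-free pricing with $n$ consumers. If $\mathsf{NP}$ has no quasi-polynomial algorithms, these thresholds persist when the numbers of types, actions and outcomes are equal.

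## 1 Introduction

Contract theory asks how payments can align incentives when effort is hidden. In many markets for services, such as outsourced model training, the party that exerts the effort also writes the contract. Bernasconi, Castiglioni and Celli [2] modeled this as the *delegation problem*. A provider posts a menu of actions with outcome-dependent payments, and each payment scheme must make the promised action the provider's own best choice.

Their main negative result excludes every constant approximation factor for deterministic menus. Their positive results give a factor $\min(n,\ell)/k$ for each constant $k$, where $\ell$ is the number of actions. This leaves open which guarantee is the right one, and how it depends on the type distribution. In this paper we show that one very simple menu is essentially optimal, in the worst case, among all efficiently computable ones.

### 1.1 Challenges, Results, and Techniques

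Let $W$ be the expected surplus that the provider could extract if it knew the user's type. Let $U$ be the revenue of the best single posted price against this random surplus.

**Negative result.** Theorem 1 shows that it is NP-hard to distinguish $\mathrm{OPT}\ge(1-\epsilon)W$ from $\mathrm{OPT}\le(1+\epsilon)U$. The distribution of the surplus may be prescribed arbitrarily, with up to $n^{1-\epsilon}$ distinct values.

**Uniform markups.** The gap cannot be widened. We always have $\mathrm{OPT}\le W$, and a menu with utility at least $U$ is computable in polynomial time (Theorem 2).

**Sharp thresholds.** Choosing the surplus distribution gives matching upper and lower bounds, including the leading constants (Corollaries 3 and 4). The ratio is $\ln n$ for uniformly distributed types. More generally, it is $\ln(1/\xi_{\min})$, where $\xi_{\min}$ is the smallest type probability, as long as this quantity is at most $n^{1-\epsilon}$. It is $1+\ln\rho$ when positive surpluses lie in $[1/\rho,1]$. The optimal additive error is $1/\mathrm e$.

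**Few actions.** The reduction behind Theorem 1 uses polynomially many actions. Theorem 5 achieves as many actions and outcomes as types, at the cost of quasi-polynomial time.

**Techniques.** Two difficulties stand in the way of a sharp constant. In the good case, almost every type must pay its full value. In the bad case, the errors from up to $n^{1-\epsilon}$ value classes must total only $\epsilon U$.

We give each type some actions of its own, which encode satisfying assignments to a sample of constraints. The type also desires any action whose assignment touches a sparse set of forbidden symbols. If all offered actions agree with one global assignment, the forbidden symbols are rarely touched. If the constraints are far from satisfiable, almost every type finds a forbidden action at least as cheap as its own actions. A disperser bounds the exceptions over all classes and prices at once. Finally, we add a denser family of forbidden symbols that is identical in all classes. It makes the cheapest price seen by a type almost independent of the type's value, which limits the revenue to that of a single price.

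### 1.2 Related Work

Hardness results for Bayesian contracts written by the principal appear in [5, 14]. Iyer et al. [18] study another model of selling services with uncertain outcomes. The model used here, and its interpretation as pricing with price floors, are from [2].

The closest results concern unit-demand pricing. A single price gives a logarithmic approximation, and the problem is APX-hard [1, 15]. Theorem 2 adapts this classical argument to costs and price floors. Briest and Krysta [4] and Briest [3] gave lower bounds of the form $\log^{\epsilon}n$ for min-buying and envy-free pricing. Chalermsook et al. [6, 7, 8] reached $\log^{1-\epsilon}n$, under assumptions stronger than $\mathsf P\ne\mathsf{NP}$. To our knowledge, even $\Omega(\log n)$ hardness was open. With arbitrary type distributions, a factor $n^{1-\epsilon}$ can be derived from the hardness of semi-induced matching [7], and we do not claim that factor as new. Recent work such as [9] compares uniform and optimal prices under distributional assumptions.

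Several ingredients have earlier sources. The case of two values is closely related to Feldman's optimal hardness of agnostically learning monomials [13]. Dinur and Safra [12] used low-error PCPs with short lists of labels for covering problems. Our use of dispersers follows Zuckerman [23]. The test in Appendix D is a large-field version of the graph tests of [16, 19, 22].

## 2 Model

### 2.1 Interaction and optimization problem

We use the model of [2]. There are $n$ types $\theta$ with probabilities $\xi_\theta>0$, a set $\mathcal A$ of $\ell$ actions, and $m$ outcomes. Action $a$ has cost $c_a\ge0$ and outcome distribution $F_a$. Type $\theta$ has reward vector $R_\theta\in[0,1]^m$.

A *payment scheme* is a pair $(a,\mathbf p)$ with $\mathbf p\in\mathbb R^m_{\ge0}$. Its *price* is $F_a^\top\mathbf p$. It is *incentive compatible* (IC) if $a$ maximizes $F_{a'}^\top\mathbf p-c_{a'}$ over $a'\in\mathcal A$. A *menu* is a finite set of IC schemes.

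The user picks a scheme maximizing $F_a^\top(R_\theta-\mathbf p)$, with ties broken in the provider's favor, and opts out if every scheme has negative utility. The provider earns the price minus the cost. $\mathrm{OPT}$ is the provider's optimal expected utility over all menus. An $r$-approximation is a menu with utility at least $\mathrm{OPT}/r$.

Call $a$ *implementable* if it belongs to some IC scheme. Its possible prices then form an interval $[l_a,\infty)$, because adding a constant to all payments preserves IC. The *price floor* $l_a$, and a scheme with any given price $x\ge l_a$, can be found by linear programming [2].

### 2.2 Surplus and value profiles

The *attainable surplus* of type $\theta$ is
$$S_\theta=\max\Big(\{0\}\cup\{F_a^\top R_\theta-c_a:\ a\text{ implementable},\ F_a^\top R_\theta\ge l_a\}\Big)\in[0,1].$$
Our two benchmarks are
$$W=\mathbb E[S_\theta],\qquad U=\max_{\tau>0}\ \tau\Pr[S_\theta\ge\tau].$$

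A *profile* with $T$ classes consists of rational weights $w_1,\dots,w_T>0$ summing to one, and rational values $v_1,\dots,v_T\in(0,1]$, not necessarily distinct. An instance *realizes* the profile with *multiplicity* $M$ if:

- all costs are zero, and each action deterministically produces its own outcome;
- there are $T$ classes of $M$ types, and each type in class $j$ has probability $w_j/M$;
- each type in class $j$ has reward $v_j$ for a nonempty set of *desired* actions, and reward zero for the others.

Such an instance has $n=TM$ types. Its benchmarks depend only on the profile:
$$W=\sum_jw_jv_j,\qquad U=\max_{\tau>0}\ \tau\sum_{j:\,v_j\ge\tau}w_j.$$
Throughout, $\log$ has base 2, and $[k]=\{1,\dots,k\}$.

## 3 Improving on a Uniform Markup is NP-Hard

Our main theorem says that, for any prescribed profile, it is hard to locate $\mathrm{OPT}$ between the two benchmarks.

**Theorem 1.** *For every $\epsilon\in(0,1)$ there is a deterministic polynomial-time reduction with the following properties. Given a sufficiently large 3CNF formula $\varphi$, it computes integers $T$ and $M$ with $|\varphi|\le T\le\mathrm{poly}(|\varphi|)$ and $M\le T^\epsilon$. Given in addition any profile with $T$ classes, it outputs an instance realizing that profile with multiplicity $M$, such that:*

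- *if $\varphi$ is satisfiable, then $\mathrm{OPT}\ge(1-\epsilon)W$;*
- *if $\varphi$ is unsatisfiable, then $\mathrm{OPT}\le(1+\epsilon)U$.*

Profiles with fewer classes are covered by splitting classes. The proof is in Appendix A.

## 4 Computing Uniform-Markup Menus

The menu with *uniform markup* $\tau>0$ offers each implementable action $a$ at price $\max\{l_a,c_a+\tau\}$. The next result holds for arbitrary costs and outcome distributions.

**Theorem 2.** *In every instance, $\mathrm{OPT}\le W$, and a uniform-markup menu with utility at least $U$ can be computed in polynomial time. Moreover:*

1. $W\le U\cdot\min\{n,\ 1+\ln(1/\xi_{\min})\}$, *where* $\xi_{\min}=\min_\theta\xi_\theta$;
2. $W\le(1+\ln\rho)\,U$ *if every positive $S_\theta$ lies in $[1/\rho,1]$;*
3. $W\le U+1/\mathrm e$.

## 5 Trade-Off between Approximation and the Type Distribution

We now show that these guarantees are tight. Since $\xi_{\min}\le1/n$, the quantity $\ln(1/\xi_{\min})$ is always at least $\ln n$.

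**Corollary 3.** *Fix $\epsilon\in(0,1)$ and an integer-valued function $\kappa$, computable in time $\mathrm{poly}(n)$, with $0\le\kappa(n)\le n^{1-\epsilon}$. Let $\lambda(n)=\ln n+\kappa(n)$. On instances with $\xi_{\min}\ge\mathrm e^{-\lambda(n)}$, a $(1+\lambda(n))$-approximation is computable in polynomial time, and computing a $(1-\epsilon)\lambda(n)$-approximation is NP-hard.*

The choice $\kappa=0$ gives uniformly distributed types. By Lemma 6 below, the hard instances are unlimited-supply unit-demand pricing instances in which each consumer has one value for a set of items. Hence both envy-free pricing and min-buying pricing with $n$ consumers are NP-hard to approximate within $(1-\epsilon)\ln n$.

The range cannot be extended to $\lambda(n)=\Omega(n)$, since [2] achieves the ratio $n/k$ for every constant $k$.

**Corollary 4.** *Fix $\epsilon>0$. Even with uniformly distributed types:*

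1. *for each rational $\rho>1$, it is NP-hard to compute a $(1+\ln\rho-\epsilon)$-approximation when all positive surpluses lie in $[1/\rho,1]$;*
2. *it is NP-hard to compute a menu with utility at least $\mathrm{OPT}-1/\mathrm e+\epsilon$.*

## 6 Instances with Few Actions

The guarantee of [2] depends on $\min(n,\ell)$, so one may ask whether the thresholds require many more actions than types. Under a stronger complexity assumption, they do not.

**Theorem 5.** *Theorem 1 holds with the additional property $n=\ell=m$, if the bound on $T$ and the dependence of the running time on $\varphi$ are relaxed to $2^{\mathrm{polylog}|\varphi|}$. Consequently, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{\mathrm{polylog}})$, no polynomial-time algorithm achieves the guarantees shown to be hard in Corollaries 3 and 4, even when $n=\ell=m$.*

We do not know how to prove this version assuming only $\mathsf P\ne\mathsf{NP}$. We also leave open the exact threshold when $\ln(1/\xi_{\min})\ge n^{1-o(1)}$.

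## References

1. G. Aggarwal, T. Feder, R. Motwani, A. Zhu. Algorithms for multi-product pricing. ICALP 2004.
2. M. Bernasconi, M. Castiglioni, A. Celli. Agent-designed contracts: How to sell hidden actions. arXiv:2402.16547, 2024.
3. P. Briest. Uniform budgets and the envy-free pricing problem. ICALP 2008.
4. P. Briest, P. Krysta. Buying cheap is expensive: Approximability of combinatorial pricing problems. SIAM J. Comput., 2011.
5. M. Castiglioni, A. Marchesi, N. Gatti. Designing menus of contracts efficiently: The power of randomization. arXiv:2202.10966, 2022.
6. P. Chalermsook, J. Chuzhoy, S. Kannan, S. Khanna. Improved hardness results for profit maximization pricing problems with unlimited supply. APPROX 2012.
7. P. Chalermsook, B. Laekhanukit, D. Nanongkai. Graph products revisited: Tight approximation hardness of induced matching, poset dimension and more. SODA 2013.
8. P. Chalermsook, B. Laekhanukit, D. Nanongkai. Independent set, induced matching, and pricing: Connections and tight (subexponential time) approximation hardnesses. FOCS 2013.
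9. T. Cui, M. Hamilton, J. Lamperski, K. Tari. Unit-demand pricing for min-buying customers. arXiv:2610.17450, 2026.
10. I. Dinur, E. Fischer, G. Kindler, R. Raz, S. Safra. PCP characterizations of NP: Toward a polynomially-small error-probability. Comput. Complexity, 2011.
11. I. Dinur, P. Harsha, G. Kindler. Polynomially low error PCPs with polyloglog n queries via modular composition. STOC 2015.
12. I. Dinur, S. Safra. On the hardness of approximating label-cover. Inf. Process. Lett., 2004.
13. V. Feldman. Optimal hardness results for maximizing agreements with monomials. CCC 2006.
14. G. Guruganesh, J. Schneider, J. Wang. Contracts under moral hazard and adverse selection. EC 2021.
15. V. Guruswami, J. Hartline, A. Karlin, D. Kempe, C. Kenyon, F. McSherry. On profit-maximizing envy-free pricing. SODA 2005.
16. J. Håstad, A. Wigderson. Simple analysis of graph tests for linearity and PCP. Random Struct. Algorithms, 2003.
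17. T. Holenstein. Parallel repetition: Simplification and the no-signaling case. Theory of Computing, 2009.
18. K. Iyer, A. Sun, H. Xu, Y. Zu. How to sell a service with uncertain outcomes. arXiv:2502.13334, 2025.
19. S. Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. FOCS 2001.
20. S. Khot, A. K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. ICALP 2006.
21. R. Raz. A parallel repetition theorem. SIAM J. Comput., 1998.
22. A. Samorodnitsky, L. Trevisan. A PCP characterization of NP with optimal amortized query complexity. STOC 2000.
23. D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. Theory of Computing, 2007.

## Appendix A. Proof of Theorem 1

### A.1 Tools

For $x\in[0,\infty]$, let $\mathrm{pay}_j(x)=x$ if $x\le v_j$, and $\mathrm{pay}_j(x)=0$ otherwise. The definition of $U$ gives
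$$\sum_jw_j\,\mathrm{pay}_j(x)\le U\quad\text{for every }x,\qquad\text{and in particular}\quad w_jv_j\le U.\tag{1}$$

**Lemma 6.** *Consider an instance realizing a profile. For a menu, let $p(a)\in[0,\infty]$ be the lowest price at which $a$ is offered. A type in class $j$ pays $\mathrm{pay}_j(x)$, where $x$ is the minimum of $p$ over its desired actions. Every function $p:\mathcal A\to[0,\infty]$ arises from some menu.*

*Proof.* Suppose $x\le v_j$. The user's best utility is $v_j-x\ge0$. Every scheme attaining it is either desired with price $x$, or undesired with price zero. By the tie-breaking rule, the user pays $x$. If $x>v_j$, only free schemes are acceptable. For the last claim, constant payment vectors are IC because costs are zero. ∎

We use the following consequence of Chebyshev's inequality.

> **(C)** A sum of pairwise independent indicator variables with total mean $\mu>0$ vanishes with probability at most $1/\mu$.

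A *constraint system* has variables $X$, an alphabet $\Sigma$, and a multiset $E$ of constraints. Each constraint consists of a set of variables and a list of *accepted* assignments to them. The *value* of the system is the largest fraction of constraints satisfied by one assignment.

**Definition 7.** An *$(N,q,h,A)$-system* is a constraint system in which $|X|,|E|,|\Sigma|\le N$, and each constraint has at most $q$ variables and at most $A$ accepted assignments. We require that $N$ and $h$ are powers of two, $h\ge\log^3N$, and $h^{4q}\le N$. It is a *yes-system* if its value is at least $1-\log^{-3}N$, and a *no-system* if its value is at most $h^{-4q}$.

We need two published results.

**Theorem 8** (Dinur et al. [10]; see [11, Section 1]). *There are a constant $q$ and a polynomial-time reduction from 3SAT to constraint systems with at most $q$ variables per constraint, with the following properties. Put $s=2^{-\sqrt{\log|\varphi|}}$. The alphabet has size $s^{-O(1)}$. The value is $1$ if $\varphi$ is satisfiable, and at most $s$ otherwise.*

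**Theorem 9** (Zuckerman [23, Theorem 1.9]). *For each $\delta\in(0,1)$ there is $K=K(\delta)\ge1$ such that the following holds. For every sufficiently large power of two $Y$ and every $s\in[Y^{-1/K},1/2]$, one can construct in time $\mathrm{poly}(Y)$ a map $\Gamma:[Y]\times[D]\to[Z]$ with*
$$Z\ge Y^{1/K},\qquad D\le K\,\frac{\log Y}{\log(1/s)},$$
*such that $|\Gamma(J\times[D])|\ge sZ$ for every $J\subseteq[Y]$ with $|J|\ge Y^\delta$.*

### A.2 The reduction

**Proposition 10.** *Fix $q\ge1$ and a rational $\delta\in(0,1/10]$, and let $K=K(\delta)$. There is an integer $C\ge1$ with the following property. Given an $(N,q,h,A)$-system with $N$ large, and a profile with $T=N^C$ classes, one can construct an instance realizing the profile with multiplicity $M\le T^{4\delta}$, where $M$ does not depend on the profile. It has*
$$\ell\le TM\cdot T^{2K\nu}\ \text{ actions},\qquad\text{where }\ \nu=\frac{\log A}{q\log h}.$$
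*The running time is polynomial in $T^{1+\nu}$ and the size of the profile. Yes-systems give $\mathrm{OPT}\ge(1-o(1))W$, and no-systems give $\mathrm{OPT}\le(1+o(1))U$. Both error terms tend to zero as $N\to\infty$, uniformly over profiles.*

*Proof.* By adding unused symbols, assume that $\Sigma$ is the field $\mathbb F_N$.

**Construction.**

*Forbidden sets.* Fix $I\subseteq\Sigma$ of size $N/h$. For a seed $(r_i,r_i')_{i\in[2q]}\in\Sigma^{4q}$, let
$$B=\{\sigma\in\Sigma:\ r_i\sigma+r_i'\in I\text{ for some }i\in[2q]\}.$$
Take a uniform seed. For each $i$, the events $r_i\sigma+r'_i\in I$ have probability $1/h$ and are pairwise independent over $\sigma$. Different values of $i$ are independent. A union bound and (C) therefore give, for each $\sigma\in\Sigma$ and each $L\subseteq\Sigma$ of size $h^2$,
$$\Pr[\sigma\in B]\le 2q/h,\qquad\Pr[B\cap L=\emptyset]\le h^{-2q}.\tag{2}$$

*Blocks.* There are $|E|N^{4q}$ pairs of a constraint and a seed. Choose a prime $P$ between this number and twice this number. Assign a pair to each element of $\mathbb F_P$, using every pair once or twice. We call the elements of $\mathbb F_P$ *blocks*, and write $b=(e,B)$ for the constraint and forbidden set of block $b$. The probability of any event for a uniform block is at most twice its probability for a uniform pair.

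*Parameters.* Since $P\le2N^{4q+1}$, we can choose $C$, depending only on $q$ and $\delta$, so that $T=N^C$ satisfies $T^\delta\ge2P^3$ and $T^{1/K}\ge P$. Put
$$Y_0=2^{\lceil3\delta\log T\rceil},\qquad Y=TY_0\le T^2,\qquad D'=\lceil\log^2N\rceil.$$
Split $[Y]$ into $T$ groups of size $Y_0$, and let $j(y)$ be the group of $y$. Take $\Gamma$ from Theorem 9 with $s=h^{-q}$, which is allowed because $h^q\le N\le P\le Y^{1/K}$. Then
$$Z\ge P,\qquad D=O(\log N),\qquad A^D\le T^{2K\nu},\qquad Y^\delta/Y_0\le T^{-\delta}.\tag{3}$$

*Types.* A type is a tuple $(y,z,u,u')\in[Y]\times\mathbb F_P^3$, and its class is $j(y)$. Thus $M=Y_0P^3\le T^{4\delta}$. The type has *private blocks* and *public blocks*
$$b_i=\Gamma(y,i)+z\bmod P\quad(i\in[D]),\qquad g_i=u+iu'\quad(i\in[D']).$$
For a uniform type in any fixed class, each $b_i$ is uniform and independent of $(u,u')$. The public blocks are uniform and pairwise independent, and their joint distribution is the same in all classes.

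*Actions.* There is a special action $a_0$. For each $(y,z)$, there is also one action $(y,z,\alpha_1,\dots,\alpha_D)$ for every choice of assignments $\alpha_i$ accepted by the constraint of $b_i$. These are the *own actions* of the types $(y,z,\cdot,\cdot)$. By (3), $\ell\le1+YPA^D\le TM\cdot T^{2K\nu}$.

Such an action *uses* the pair $(x,\sigma)$ if some $\alpha_i$ assigns $\sigma$ to $x$. A block $(e,B)$ *catches* an action if the action uses some $(x,\sigma)$ with $x$ a variable of $e$ and $\sigma\in B$.

*Rewards.* A type desires $a_0$, its own actions, and every action caught by one of its private or public blocks. Together with the profile, this specifies the instance, within the stated time.

**Completeness.** Let $\sigma^*:X\to\Sigma$ satisfy at least a $1-\log^{-3}N$ fraction of the constraints. For each $(y,z)$ whose $D$ private constraints are all satisfied by $\sigma^*$, offer the own action obtained by restricting $\sigma^*$, at price $v_{j(y)}$. Offer nothing else.

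Call a block $(e,B)$ *safe* if $\sigma^*$ satisfies $e$ and $\sigma^*(x)\notin B$ for every variable $x$ of $e$. By (2), a uniform block is unsafe with probability at most
$$2\big(\log^{-3}N+2q^2/h\big)=O(\log^{-3}N).$$
Each type has $D+D'=O(\log^2N)$ blocks. Hence, in each class, all but an $O(1/\log N)$ fraction of the types have only safe blocks.

Offered actions use only pairs $(x,\sigma^*(x))$, so safe blocks catch none of them. A type in class $j$ with only safe blocks therefore desires exactly one offered action, whose price is $v_j$. By Lemma 6, $\mathrm{OPT}\ge(1-o(1))W$.

**Soundness.** Consider a no-system and any prices $p:\mathcal A\to[0,\infty]$. Let $\pi(x,\sigma)$ be the lowest price of an action using $(x,\sigma)$. Let $\pi(b)$ be the lowest price of an action caught by block $b$. Minima over empty sets are $\infty$.

For each variable $x$, let $L_x$ consist of $h^2$ symbols $\sigma$ with the smallest values of $\pi(x,\sigma)$, breaking ties arbitrarily. Call a block $(e,B)$ *bad* if at least one of the following holds:

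- (i) $e$ accepts an assignment that gives each of its variables $x$ a symbol in $L_x$;
- (ii) $B\cap L_x=\emptyset$ for some variable $x$ of $e$.

Call $(y,z)$ *exceptional* if all its private blocks are bad.

**Claim 11.** *The types with exceptional $(y,z)$ contribute at most $T^{-\delta}U$ to the provider's utility.*

*Proof.* Assign to each $x$ an independent uniform symbol from $L_x$. Each constraint as in (i) is then satisfied with probability at least $h^{-2q}$. The value of the system is at most $h^{-4q}$, so such constraints form at most an $h^{-2q}$ fraction of $E$. By (2), condition (ii) has probability at most $qh^{-2q}$ for a uniform pair. Thus at most $2(q+1)h^{-2q}P$ blocks are bad.

Fix $z$. Since $Z\ge P$, each residue modulo $P$ occurs at most $2Z/P$ times in $[Z]$. The number of $r\in[Z]$ for which $r+z\bmod P$ is bad is therefore at most
$$4(q+1)h^{-2q}Z<h^{-q}Z$$
for large $N$. By Theorem 9, fewer than $Y^\delta$ values of $y$ make $(y,z)$ exceptional.

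So there are at most $PY^\delta$ exceptional pairs. The types sharing a pair in class $j$ have total probability $w_j/(Y_0P)$, and each pays at most $v_j$. By (1) and (3), the total contribution is at most $UY^\delta/Y_0\le T^{-\delta}U$. ∎

**Claim 12.** *If $(y,z)$ is not exceptional, each of its own actions has price at least $\min_i\pi(b_i)$.*

*Proof.* Let $b_i=(e,B)$ be a private block that is not bad, and let $a=(y,z,\alpha_1,\dots,\alpha_D)$. Since (i) fails, some variable $x$ of $e$ has $\alpha_i(x)\notin L_x$. Since (ii) fails, there is $\sigma\in B\cap L_x$. Then
$$\pi(b_i)\le\pi(x,\sigma)\le\pi(x,\alpha_i(x))\le p(a).\qquad∎$$

Define $\gamma=\gamma(u,u')=\min\{p(a_0),\pi(g_1),\dots,\pi(g_{D'})\}$.

**Claim 13.** *For independent uniform $b,u,u'\in\mathbb F_P$, we have $\Pr[\pi(b)<\gamma]\le(1+\ln D')/D'$.*

*Proof.* Order the blocks by nondecreasing $\pi$, and suppose $b$ is in position $r$. The event $\pi(b)<\gamma$ requires every public block to avoid the first $r$ positions. By (C), this has probability at most $\min\{1,P/(D'r)\}$. Averaging over $r\in[P]$ gives at most
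$$\int_0^1\min\Big\{1,\frac1{D'x}\Big\}\,dx=\frac{1+\ln D'}{D'}.\qquad∎$$

By Claim 12, the cheapest desired action of a non-exceptional type has price $\min\{\gamma,\pi(b_1),\dots,\pi(b_D)\}$. By Lemma 6, such a type in class $j$ pays at most
$$\mathrm{pay}_j(\gamma)+\sum_{i=1}^D\mathrm{pay}_j(\pi(b_i))\,\mathbf 1[\pi(b_i)<\gamma].$$
This expression is nonnegative, so averaging it over all types bounds the contribution of the non-exceptional ones. In every class, and for every $i$, the triple $(b_i,u,u')$ is uniform on $\mathbb F_P^3$. We may therefore move the sum over classes inside the expectation. Using Claim 11, then (1) and Claim 13, the provider's utility is at most
$$\begin{aligned}
&T^{-\delta}U+\mathbb E\Big[\sum_jw_j\,\mathrm{pay}_j(\gamma)\Big]+D\,\mathbb E\Big[\mathbf 1[\pi(b)<\gamma]\sum_jw_j\,\mathrm{pay}_j(\pi(b))\Big]\\
&\qquad\le U\Big(T^{-\delta}+1+\frac{D(1+\ln D')}{D'}\Big)=(1+o(1))U.
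\end{aligned}$$
The last step uses $D=O(\log N)$ and $D'\ge\log^2N$. This proves Proposition 10. ∎

### A.3 Conclusion of the proof

Apply Theorem 8 to $\varphi$. Let $N=\mathrm{poly}(|\varphi|)$ be a power of two that bounds $|\varphi|$, $|X|$, $|E|$ and $|\Sigma|$. Let $h$ be the largest power of two with $h^{4q}\le1/s$.

Then $h^{4q}\le N$, and $h=2^{\Theta(\sqrt{\log|\varphi|})}\ge\log^3N$ for large $\varphi$. We may take $A=|\Sigma|^q=h^{O(1)}$, so $\nu=O(1)$. Satisfiable formulas give yes-systems, and unsatisfiable formulas give no-systems. Proposition 10, with a rational $\delta\le\epsilon/10$, proves Theorem 1. ∎

## Appendix B. Computing Uniform-Markup Menus (Section 4)

*Proof of Theorem 2.* If type $\theta$ selects action $a$ at price $x$, then $l_a\le x\le F_a^\top R_\theta$. The provider thus earns at most $S_\theta$, so $\mathrm{OPT}\le W$.

With markup $\tau$, every scheme earns the provider at least $\tau$. If $S_\theta\ge\tau$, the action attaining $S_\theta$ satisfies $F_a^\top R_\theta\ge\max\{l_a,c_a+\tau\}$, so this type does not opt out. The menu therefore earns at least $\tau\Pr[S_\theta\ge\tau]$. Trying each positive $S_\theta$ as $\tau$ gives utility at least $U$. If no surplus is positive, then $W=U=0$ and any markup works.

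For item 1, order the types so that $S_1\ge\dots\ge S_n$, and let $\mu_i=\xi_1+\dots+\xi_i$. Then $S_i\le U/\mu_i$, so $W\le U\sum_i\xi_i/\mu_i$. Each term of the sum is at most one. For $i\ge2$, the term is also at most $\ln(\mu_i/\mu_{i-1})$. Hence the sum is at most $\min\{n,1+\ln(1/\xi_1)\}$.

For the other items, write $W=\int_0^1\Pr[S_\theta\ge\tau]\,d\tau$ and use $\Pr[S_\theta\ge\tau]\le\min\{1,U/\tau\}$. Under the hypothesis of item 2, the integrand is constant on $(0,1/\rho]$. That interval contributes at most $U$, and the rest contributes at most $U\ln\rho$. In general, $W\le U+U\ln(1/U)\le U+1/\mathrm e$. ∎

## Appendix C. Approximation and the Type Distribution (Section 5)

*Proof of Corollary 3.* The upper bound is Theorem 2. For the lower bound, apply Theorem 1 with $\epsilon'=\epsilon/4$. Let $n=TM\le T^{1+\epsilon'}$, $\kappa=\kappa(n)$ and $g=1+\kappa/T$. Since $(1+\epsilon')(1-\epsilon)<1$, we have $g=1+o(1)$. Define
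$$\mu_j=\frac jT\,g^{j-T}\quad(0\le j\le T),\qquad w_j=\mu_j-\mu_{j-1},\qquad v_j=\frac{\mu_1}{\mu_j}\quad(j\in[T]).$$
These numbers have polynomially many bits, and the weights sum to one. Moreover, $w_j\ge g^{j-T}/T\ge\mathrm e^{-\kappa}/T$. Thus $\xi_{\min}\ge\mathrm e^{-\kappa}/n=\mathrm e^{-\lambda(n)}$.

The values are decreasing and $v_j\mu_j=\mu_1$, so $U=\mu_1$. Hence
$$\frac WU=\sum_{j=1}^T\Big(1-\frac{1-1/j}{g}\Big)=\frac{\kappa+\sum_{j\le T}1/j}{g}\ge\frac{\kappa+\ln T}{g}\ge\frac{\lambda(n)}{(1+\epsilon')g}.$$
The ratio between the two bounds in Theorem 1 is at least $\frac{1-\epsilon'}{(1+\epsilon')^2g}\lambda(n)$. This exceeds $(1-\epsilon)\lambda(n)$ for large $T$. Evaluating a $(1-\epsilon)\lambda(n)$-approximate menu would therefore decide whether $\varphi$ is satisfiable. ∎

*Proof of Corollary 4.* Take $w_j=1/T$ and $v_j=\min\{1,T/(\rho j)\}\in[1/\rho,1]$. At most $T/(\rho\tau)$ classes have value at least $\tau$, so $U\le1/\rho$. As $T\to\infty$,
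$$W\to\int_0^1\min\Big\{1,\frac1{\rho x}\Big\}\,dx=\frac{1+\ln\rho}{\rho}.$$
With a small enough error parameter, Theorem 1 gives a multiplicative gap arbitrarily close to $1+\ln\rho$. It also gives an additive gap arbitrarily close to $(\ln\rho)/\rho$. The latter tends to $1/\mathrm e$ as the rational $\rho$ approaches $\mathrm e$. ∎

## Appendix D. Instances with Few Actions (Section 6)

We construct systems for which the exponent $\nu$ in Proposition 10 is arbitrarily small. We start from two further published results.

**Theorem 14** (Khot and Ponnuswami [20]). *A reduction running in time $2^{O(\log^2|\varphi|)}$ maps $\varphi$ to a system of linear equations over $\mathbb F_2$ on $n_1\ge|\varphi|$ variables. Each equation has three variables, and each variable occurs in seven equations. The value is at least $1-2^{-\Omega(\sqrt{\log n_1})}$ if $\varphi$ is satisfiable, and at most $1-\Omega(\log^{-3}n_1)$ otherwise.*

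**Theorem 15** (Raz [21]; Holenstein [17]). *If a two-prover game with answers of constant size has value at most $1-\eta$, then its $r$-fold parallel repetition has value at most $2^{-\Omega(\eta^3r)}$.*

**Lemma 16.** *For each fixed integer $t\ge1$, put $q=t^2+2t$. There is a quasi-polynomial-time reduction from 3SAT to $(N,q,h,h^{26t})$-systems with $|\varphi|\le N\le2^{\mathrm{polylog}|\varphi|}$. It maps satisfiable formulas to yes-systems and unsatisfiable formulas to no-systems.*

*Proof.* Take the equations of Theorem 14 and form the equation–variable game. One prover receives a random equation and answers with one of its four solutions, which we parametrize affinely by $\mathbb F_2^2$. The other receives a random variable of that equation and answers with a bit. They win if the answers agree. If the equations have value $1-\eta$, the game has value between $1-\eta$ and $1-\eta/3$.

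Repeat the game $r=\mathrm{polylog}\,n_1$ times in parallel. We obtain a biregular bipartite graph with left labels $z_u\in\mathbb F_2^{2r}$ and right labels $z_v\in\mathbb F_2^r$. An edge $f=(u,v)$ is satisfied when $z_v=L_fz_u+d_f$, for a matrix $L_f$ and a vector $d_f$ over $\mathbb F_2$. If $\varphi$ is satisfiable, some labeling violates at most an $r2^{-\Omega(\sqrt{\log n_1})}$ fraction of the edges. Otherwise, by Theorem 15 and for a suitable $r$, no labeling satisfies more than a $1/n_1$ fraction.

**Construction.** Let $h=2^{\lceil\log^{1/4}n_1\rceil}$, and let $\mathbb F$ be the field of size $Q=h^{13}$. The alphabet is $\mathbb F$. The variables are the entries of tables $\Phi_v:\mathbb F^r\to\mathbb F$ for right vertices and $\Psi_u:\mathbb F^{2r}\to\mathbb F$ for left vertices.

There is one constraint for each choice of a right vertex $v$, edges $f_j=(u_j,v)$, and vectors $x_i\in\mathbb F^r$ and $y_j\in\mathbb F^{2r}$, where $i,j\in[t]$ and repetitions are allowed. It requires, for all $i,j\in[t]$,
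$$\Delta_{ij}:=\Psi_{u_j}(y_j+L_{f_j}^\top x_i)+\Psi_{u_j}(y_j)+\Phi_v(x_i)+\langle x_i,d_{f_j}\rangle=0.$$
It involves at most $q$ variables. An accepted assignment is determined by the $2t$ values $\Phi_v(x_i)$ and $\Psi_{u_j}(y_j)$, so there are at most $Q^{2t}=h^{26t}$ of them.

Choose a power of two $N$ with $n_1\le N\le2^{\mathrm{polylog}\,n_1}$ that bounds the size of the system. For large $n_1$, we have $h\ge\log^3N$ and $h^{4q}\le N$.

**Completeness.** Given a labeling, set $\Phi_v(x)=\langle x,z_v\rangle$ and $\Psi_u(y)=\langle y,z_u\rangle$. Then $\Delta_{ij}=\langle x_i,L_{f_j}z_{u_j}+d_{f_j}+z_v\rangle$, which vanishes when $f_j$ is satisfied. By regularity, each $f_j$ is a uniform edge. The fraction of violated constraints is thus at most $tr2^{-\Omega(\sqrt{\log n_1})}\le\log^{-3}N$.

**Soundness.** Let $\chi(a)=(-1)^{\mathrm{Tr}(a)}$, where $\mathrm{Tr}:\mathbb F\to\mathbb F_2$ is the trace. For any tables, the fraction of satisfied constraints equals
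$$Q^{-t^2}\sum_{\Lambda\in\mathbb F^{t\times t}}\mathcal E_\Lambda,\qquad\mathcal E_\Lambda=\mathbb E\prod_{i,j}\chi(\Lambda_{ij}\Delta_{ij}).$$
We show that $|\mathcal E_\Lambda|\le n_1^{-1/2}$ for $\Lambda\ne0$. By symmetry, assume $\mu:=\Lambda_{11}\ne0$.

For each $v$, fix the $x_i$ with $i\ge2$ and the $(f_j,y_j)$ with $j\ge2$ so as to maximize the absolute value of the conditional expectation. The factors with $j\ge2$ now depend only on $v$ and $x_1$. The factors with $j=1$ and $i\ge2$ depend only on $f_1$ and $y_1$. Put $\psi_u=\chi(\mu\Psi_u)$. There are then $\pm1$-valued functions $\alpha_v$ and $\beta_f$ such that
$$|\mathcal E_\Lambda|\le\mathbb E_{f=(u,v)}\Big|\mathbb E_{x,y}\big[\alpha_v(x)\,\beta_f(y)\,\psi_u(y+L_f^\top x)\,\chi(\mu\langle x,d_f\rangle)\big]\Big|.$$
In the Fourier basis of characters $\chi(\mu\langle\cdot,z\rangle)$, the inner expectation is
$$\sum_{z\in\mathbb F^{2r}}\hat\psi_u(z)\,\hat\beta_f(z)\,\hat\alpha_v(L_fz+d_f).$$
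The Cauchy–Schwarz inequality, Parseval's identity and Jensen's inequality give
$$\mathcal E_\Lambda^2\le\mathbb E_{f=(u,v)}\sum_z\hat\psi_u(z)^2\,\hat\alpha_v(L_fz+d_f)^2.\tag{4}$$

Draw labels over $\mathbb F$ independently, with $z_u$ distributed as $\hat\psi_u^2$ and $z_v$ as $\hat\alpha_v^2$. The right side of (4) is the expected fraction of edges with $z_v=L_fz_u+d_f$. Now apply, to every coordinate, an $\mathbb F_2$-linear map $\mathbb F\to\mathbb F_2$ that sends $1$ to $1$. Since $L_f$ and $d_f$ have entries in $\mathbb F_2$, all these equalities are preserved, and we obtain a labeling of the repeated game. Hence $\mathcal E_\Lambda^2\le1/n_1$.

The value of the system is therefore at most $h^{-13t^2}+n_1^{-1/2}$. This is at most $h^{-4q}$ for large $n_1$, because $13t^2>4q$. ∎

*Proof of Theorem 5.* Fix a rational $\delta\le\epsilon/10$. The constant $K=K(\delta)$ does not depend on $q$, so we may choose $t\ge52K/\delta$. The systems of Lemma 16 have $\nu=26t/q\le26/t$, and hence $2K\nu\le\delta$.

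Proposition 10 gives an instance with $M\le T^{4\delta}$ and $\ell\le TM\cdot T^\delta$. Replace each type by $\lceil T^\delta\rceil$ equiprobable copies. The new multiplicity is at most $T^\epsilon$, and now $n\ge\ell$. Add actions that no type desires, each with its own outcome, until $n=\ell=m$. By Lemma 6, neither change affects $\mathrm{OPT}$. The profiles of Appendix C then give the stated consequences. ∎
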